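\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rat}{\dashrightarrow}
\newcommand{\eps}{\varepsilon}

\begin{document}
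\title[Dynamical rank of solvable birational groups]{The dynamical rank of solvable groups of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Dinh--Sibony and Zhang, a solvable group of automorphisms of an $n$-dimensional projective manifold is, up to finite index and modulo its elements of zero entropy, free abelian of rank at most $n-1$. In this paper, we prove the same statement for solvable groups of birational transformations of an arbitrary complex projective variety. In particular, it holds for the Cremona group of every rank, where the bound is sharp.
\end{abstract}

\maketitle

\section{Introduction}
The first dynamical degree $\lambda_1(g)$ of a birational transformation $g$ measures how fast the degrees of its iterates grow. It is natural to ask how many independent transformations with $\lambda_1>1$ a commutative or solvable group can contain. For automorphisms the answer is known. Dinh and Sibony \cite{DS1} proved that a commutative group of automorphisms of a compact K\"ahler $n$-fold, all of whose nontrivial elements satisfy $\lambda_1>1$, is free abelian of rank at most $n-1$. Keum, Oguiso and Zhang \cite{KOZ} conjectured an extension to solvable groups, which Zhang \cite{Zhang} established in his theorem of Tits type.

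These proofs use the representation of the group on cohomology, and birational transformations have no such representation. The birational statement is known for surfaces and for some special classes of varieties (see \S\ref{sect-degrees}). To our knowledge, it has remained open for the Cremona group $\Bir(\PP^n)$ with $n\geq 3$, even for commutative subgroups.

In this paper, we prove it for all varieties. For a group $G$ of birational transformations, let $N(G)=\{g\in G\mid \lambda_1(g)=1\}$ be its set of elements of zero entropy. Our main result is the following.

\begin{theorem*}[\ref{thm-main}]
Let $X$ be a complex projective variety of dimension $n\geq1$ and let $G\subset\Bir(X)$ be a virtually solvable group. Then there are a normal subgroup $G_1\subset G$ of index at most $n!$ and homomorphisms $\chi_1,\dots,\chi_n\colon G_1\to\RR$ with sum zero such that
\begin{enumerate}
\item $\log\lambda_1(g)=\max_i\chi_i(g)$ for every $g\in G_1$;
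\item $N(G_1)$ is a normal subgroup, and $G_1/N(G_1)$ is free abelian of rank at most $n-1$.
\end{enumerate}
\end{theorem*}

The group $G$ need not be finitely generated. For commutative groups we obtain the birational form of the Dinh--Sibony theorem.

\begin{corollary*}[\ref{cor-main}]
Let $G\subset \Bir(X)$ be a commutative group such that $\lambda_1(g)>1$ for all $g\neq1$. Then $G\cong\ZZ^r$ with $r\leq n-1$. The bound is attained for $X=\PP^n$.
\end{corollary*}

For automorphisms, cohomology is used twice. Its finite dimension produces the characters, and its integral structure makes their image discrete. To find the characters, we carry out the inductive construction of \cite{DS1,Zhang} with multilinear forms on the space of divisor classes on all models of $X$. This space has infinite dimension, but Siu's inequality bounds the number of eigenvalues on the relevant cones by $n$. That is enough for a theorem of Lie--Kolchin type.

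To prove discreteness, we pass to the generic fibers of invariant fibrations. We show that a transformation with $\lambda_1$ close to $1$ becomes a pseudo-automorphism of a model of the fiber whose Picard number is bounded. The bound comes from Birkar's theorems on Fano fibrations.

\subsection*{Organization of the paper}
In \S\ref{sect-degrees} we fix notation and review the known cases. In \S\ref{sect-characters} we construct the characters. In \S\ref{sect-generalities} we collect the facts on Fano fibrations that we need, and in \S\ref{sect-small} we use them to bound the Picard numbers of certain minimal models. In \S\ref{sect-gap} we apply this bound to dynamical degrees close to $1$. The main theorem is proved in \S\ref{sect-main}.

\section{Dynamical degrees}\label{sect-degrees}
In this section, we recall the definition of the first dynamical degree and the inequalities used to estimate it. We work over a field $k$ which is either $\CC$ or the algebraic closure of the function field of a complex variety. In both cases $k$ is abstractly isomorphic to $\CC$.

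Let $X$ be a projective variety of dimension $n$. A \emph{model} of $X$ is a normal projective variety with function field $k(X)$. Let $\cN(X)$ be the direct limit, under pullback, of the real N\'eron--Severi spaces of all models. Nef, big and pseudo-effective classes and intersection numbers make sense in $\cN(X)$. We write $\alpha\leq\beta$ if $\beta-\alpha$ is pseudo-effective.

Let $\varphi$ be an automorphism of the field $k(X)$ with $\varphi(k)=k$. By transport of structure, $\varphi$ acts on models, on divisorial valuations and on $\cN(X)$, preserving all the notions above. For a nef and big class $H$, set
$$\lambda_1(\varphi)=\lim_{m\to\infty}(\varphi^mH\cdot H^{n-1})^{1/m}.$$
The limit exists by \eqref{eq-siu} below. It does not depend on $H$, since any two big classes are bounded by multiples of each other. For $g\in\Bir(X)$ we put $\lambda_1(g)=\lambda_1(g^*)$; see \cite{DS2,Dang}. It is invariant under conjugation, and $\lambda_1(g^m)=\lambda_1(g)^m$ for $m\geq1$. By log-concavity, $\lambda_1(g)=1$ if and only if all dynamical degrees of $g$ equal $1$. This is what we mean by zero entropy. On a point we set $\lambda_1=1$.

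Let $1\leq p\leq n$, fix nef classes $A_1,\dots,A_{n-p}$, and write
\begin{equation}\label{eq-form}
\Omega(D_1\cdots D_p)=A_1\cdots A_{n-p}\cdot D_1\cdots D_p.
\end{equation}
Let $D$ and $P$ be nef, and let $\gamma$ be a product of the appropriate number of nef classes. We have the Khovanskii--Teissier inequality (for $p\geq2$) and Siu's inequality:
\begin{align}
\Omega(D^2\gamma)\,\Omega(P^2\gamma)&\leq\Omega(DP\gamma)^2,\label{eq-kt}\\
\Omega(P^p)\,\Omega(D\gamma)&\leq p\,\Omega(DP^{p-1})\,\Omega(P\gamma).\label{eq-siu}
\end{align}
Indeed, by continuity and homogeneity we may assume that all the classes are very ample on one model. We then apply \cite[Theorems 1.6.3 and 2.2.15]{Laz} on a general complete intersection of the $A_i$.

\subsection*{Known cases}
Zhang's theorem was extended to automorphisms in positive characteristic by Hu \cite{Hu}. For birational transformations of surfaces, the structure of solvable groups follows from the action on an infinite-dimensional hyperbolic space; see Cantat \cite{Cantat}, Blanc--Cantat \cite{BC}, D\'eserti \cite{Deserti} and Urech \cite{Urech}. Oguiso \cite{Oguiso} treated hyperk\"ahler manifolds, whose birational transformations act on $H^2$. In higher dimension, Dang and Favre \cite{DF} studied the action of a single map on completions of $\cN(X)$, and Xie \cite{Xie} derived recursive estimates for degrees from inequalities like \eqref{eq-siu}. Recent work on solvable subgroups of $\Bir(X)$, such as \cite{Golota}, bounds their derived length. We do not address the separate question of whether a subgroup of $\Bir(X)$ without free subgroups is virtually solvable.

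\section{Characters of solvable groups}\label{sect-characters}
In this section, we prove that $\log\lambda_1$ is virtually a maximum of $n$ characters. Fix a nef and big class $H\in\cN(X)$.

\subsection{Positive forms}
We give the space of symmetric $p$-linear forms on $\cN(X)$ the topology of pointwise convergence.

\begin{definition}
A \emph{positive form of order $p$} is a nonzero form in the closure of the set of forms \eqref{eq-form}. A positive form of order $0$ is a positive number. If $\Omega$ is a positive form of order $p\geq1$, then $\cC(\Omega)$ is the closure of the set of forms $\Omega(A\,\cdot\,)$ with $A$ nef.
\end{definition}

A positive form $\Omega$ satisfies \eqref{eq-kt} and \eqref{eq-siu}, and on nef classes it is increasing in each variable for the order $\leq$. Every nef class is bounded by a multiple of $H$, and nef classes span $\cN(X)$. Hence $\Omega$ is strictly positive on products of nef and big classes. By Tychonoff's theorem, the positive forms with $\Omega(H^p)=1$ make up a compact set. The nonzero elements of $\cC(\Omega)$ are positive forms of order $p-1$, so $\cC(\Omega)$ is a nonzero convex cone with a compact base.

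The group $\Bir(X)$ acts on forms by $(g\Omega)(D_1\cdots D_p)=\Omega(g^*D_1\cdots g^*D_p)$. If $\Omega$ is an eigenvector of $g$, then $g$ preserves $\cC(\Omega)$.

In the next two lemmas, $g$ is fixed, $H_m=(g^m)^*H$, and $\Omega$ is a positive form of order $p\geq1$ with $g\Omega=e^a\Omega$. Put $u_m=\Omega(H_mH^{p-1})$. Inequality \eqref{eq-siu} with $P=H_s$ and $D=H_{s+t}$ gives $u_0u_{s+t}\leq p\,u_su_t$. Therefore
$$\mu(\Omega)=\lim_{m\to\infty}\tfrac1m\log u_m$$
exists. It is at least $a/p$ by \eqref{eq-kt}, and it equals $a$ when $p=1$.

\begin{lemma}\label{lem-triangular}
Suppose that $p\geq2$ and that $0\neq\Omega'\in\cC(\Omega)$ satisfies $g\Omega'=e^{a'}\Omega'$. Then $\mu(\Omega)=\max\{a-a',\mu(\Omega')\}$.
\end{lemma}

\begin{proof}
Put $v_m=\Omega'(H_mH^{p-2})$. Apply \eqref{eq-siu} to $(P,D,\gamma)=(H,H_m,AH^{p-2})$ and to $(P,D,\gamma)=(H_m,A,H^{p-1})$, and let $\Omega(A\,\cdot\,)$ tend to $\Omega'$. We get
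$$u_0v_m\leq p\,u_mv_0,\qquad e^{ma}u_0\leq p\,e^{ma'}u_m.$$
Hence $\mu(\Omega)\geq\max\{a-a',\mu(\Omega')\}$.

For the converse, we claim that for nef classes $A,B,D$ and a product $\gamma$ of nef classes,
\begin{equation}\label{eq-cramer}
\Omega(D\gamma)\Omega(AB^{p-1})\leq2^{p-1}\bigl(\Omega(DB^{p-1})\Omega(A\gamma)+\Omega(ADB^{p-2})\Omega(B\gamma)\bigr).
\end{equation}
We may assume that $A,B,D$ are big. The numbers $c_j=\Omega(DA^jB^{p-1-j})$ are positive and log-concave by \eqref{eq-kt}. So $t^jc_j\leq c_0$ for $t=c_0/c_1$. The class $P=B+tA$ then satisfies
$$\Omega(DP^{p-1})\leq2^{p-1}c_0,\qquad\Omega(P^p)\geq pt\,\Omega(AB^{p-1}).$$
Substituting in \eqref{eq-siu} and dividing by $pt$ gives \eqref{eq-cramer}.

Now take $B=H_m$, $D=H_{2m}$ and $\gamma=H^{p-1}$, and again let $\Omega(A\,\cdot\,)$ tend to $\Omega'$. We obtain
$$u_{2m}v_0\leq2^{p-1}u_m\bigl(e^{m(a-a')}v_0+v_m\bigr).$$
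Thus $2\mu(\Omega)\leq\mu(\Omega)+\max\{a-a',\mu(\Omega')\}$.
\end{proof}

\begin{lemma}\label{lem-eigenvalues}
The map $g$ has at most $p$ eigenvalues with an eigenvector in $\cC(\Omega)$.
\end{lemma}

\begin{proof}
Suppose that $\Omega_0,\dots,\Omega_p\in\cC(\Omega)$ are eigenvectors with distinct eigenvalues $e^{a_0},\dots,e^{a_p}$, normalized by $\Omega_j(H^{p-1})=1$. For $T\gg0$, put $m_i=\lfloor Ta_i\rfloor$ and $\gamma_i=H_{m_i}^{p-1}$. The numbers
$$x_{ij}=e^{-Ta_j^2/2}\,\Omega_j(\gamma_i)=e^{m_ia_j-Ta_j^2/2}$$
satisfy $\log(x_{ij}/x_{ii})=-T(a_i-a_j)^2/2+O(1)$. Fix $T$ so large that $x_{ii}>\frac p{p+1}\sum_jx_{ij}$ for every $i$.

By the definition of $\cC(\Omega)$, there are nef and big classes $A_j$ with $\Omega(A_j\gamma_i)$ arbitrarily close to $x_{ij}$ for all $i,j$. Put $P=\sum_jA_j$. Then \eqref{eq-siu} gives
$$p<\sum_{i=0}^p\frac{\Omega(A_i\gamma_i)}{\Omega(P\gamma_i)}\leq p\sum_{i=0}^p\frac{\Omega(A_iP^{p-1})}{\Omega(P^p)}=p,$$
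a contradiction.
\end{proof}

\subsection{A theorem of Lie--Kolchin type}
The following lemma replaces the finite-dimensional theorem for cones in \cite{KOZ}.

\begin{lemma}\label{lem-lk}
Let $\cC$ be a nonzero convex cone with a compact base in a Hausdorff locally convex space. Let $G$ be a solvable group of continuous linear automorphisms preserving $\cC$. Suppose that each element of $G$ has at most $p$ eigenvalues with an eigenvector in $\cC$. Then a subgroup of finite index in $G$ has a common eigenvector in $\cC$.
\end{lemma}

\begin{proof}
We use induction on the least $l$ such that the $l$-th derived subgroup $G^{(l)}$ acts on $\cC$ by scalars. The case $l=0$ is trivial. Otherwise put $A=G^{(l-1)}$.

By the Schauder--Tychonoff theorem, each element of $G$ has an eigenvector in every nonzero closed convex subcone that it preserves. For $g,h\in A$ we have $hgh^{-1}=cg$ on $\cC$, for some $c>0$. The eigenvalues of $g$ on $\cC$ form a nonempty finite set stable under multiplication by $c$, so $c=1$. Thus $A$ acts on $\cC$ by commuting maps. Passing successively to cones of eigenvectors, we see that finitely many elements of $A$ have a common eigenvector in $\cC$. By compactness, so does $A$.

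At most $p$ characters $A\to\RR_{>0}$ arise from such eigenvectors. Indeed, the logarithms of $p+1$ distinct characters would map $A$ onto a subgroup of $\RR^{p+1}$ contained in no hyperplane $x_i=x_j$. Such a subgroup is not contained in the union of these hyperplanes, so some element would have $p+1$ eigenvalues.

Since $A$ is normal, $G$ permutes the finitely many corresponding cones of eigenvectors. The stabilizer of one of them has finite index, and its $(l-1)$-th derived subgroup acts on that cone by scalars. We conclude by induction.
\end{proof}

\begin{theorem}\label{thm-characters}
Let $G\subset\Bir(X)$ be virtually solvable. There are a subgroup $G_0$ of finite index and homomorphisms $\chi_1,\dots,\chi_n\colon G_0\to\RR$ with sum zero such that $\log\lambda_1=\max_i\chi_i$ on $G_0$.
\end{theorem}

\begin{proof}
The intersection form $\Omega_n$ is $G$-invariant. We apply Lemmas \ref{lem-eigenvalues} and \ref{lem-lk} repeatedly. This gives a subgroup $G_0$ of finite index and positive forms $\Omega_{p-1}\in\cC(\Omega_p)$, for $p=n,\dots,1$, such that $g\Omega_p=e^{a_p(g)}\Omega_p$ for all $g\in G_0$. The $a_p$ are homomorphisms and $a_0=a_n=0$. Put $\chi_p=a_p-a_{p-1}$. By Lemma \ref{lem-triangular}, $\log\lambda_1(g)=\mu(\Omega_n)=\max_p\chi_p(g)$.
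\end{proof}

\section{Generalities on Fano fibrations}\label{sect-generalities}
In this section, we collect the results from birational geometry that will be used to prove discreteness. Pairs are projective and have rational coefficients. We write $a_B(v)$ for the log discrepancy of a divisorial valuation $v$ with respect to $(Y,B)$. We extend it by $a_B(m\ord_P)=m\,a_B(\ord_P)$, and we give the trivial valuation log discrepancy $0$.

\subsection{Birkar's theorems}

\begin{theorem}[\cite{BAB}, Theorems 1.1 and 1.8]\label{thm-bab}
Fix $d$, $r$ and $\eps>0$.
\begin{enumerate}
\item The $\eps$-lc Fano varieties of dimension $d$ form a bounded family.
\item There is $t>0$ with the following property. Let $(Y,B)$ be $\eps$-lc of dimension $d$, let $A$ be very ample with $A^d\leq r$, and let $M\geq0$ be $\QQ$-Cartier. If $A-B$ and $A-M$ are pseudo-effective, then $(Y,B+tM)$ is lc.
\end{enumerate}
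\end{theorem}

\begin{theorem}[\cite{BFT}, Theorems 1.2 and 1.3]\label{thm-ft}
Fix $d$, $r$ and $\eps>0$. Consider $\eps$-lc pairs $(Y,B)$ of dimension $d$ with a contraction $\pi\colon Y\to Z$, possibly birational, such that $-K_Y$ is big over $Z$ and $K_Y+B\sim_\QQ\pi^*L$. Assume that $Z$ has a very ample divisor $A$ with $A^{\dim Z}\leq r$ and $A-L$ ample. Then the varieties $Y$ form a bounded family. If $D$ is a reduced divisor and $B-\frac12D$ is effective, then the pairs $(Y,D)$ are log bounded.
\end{theorem}

The next statement is the form of Birkar's theorem on singularities of Fano fibrations that we need.

\begin{lemma}\label{lem-base}
For all $d$ and $\eps>0$ there is $\delta>0$ with the following property. Let $(Y,B)$ be $\eps$-lc of dimension $d$, and let $\pi\colon Y\to Z$ be a contraction with $-K_Y$ big over $Z$ and $K_Y+B\sim_\QQ\pi^*L$. Let $A$ be an ample $\QQ$-divisor on $Z$. Then there is a $\delta$-lc pair $(Z,\Delta)$ such that $K_Z+\Delta\sim_\QQ L+A$ and $a_\Delta(v|_{k(Z)})\leq a_B(v)$ for every divisorial valuation $v$ of $k(Y)$.
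\end{lemma}

\begin{proof}
Let $q\colon\tilde Z\to Z$ be a sufficiently high resolution. By \cite[Theorem 0.2]{Ambro}, $q^*L\sim_\QQ K_{\tilde Z}+\tilde B+M$, where $M$ is nef and the crepant pullbacks of $\tilde B$ are the discriminants of $(Y,B)$ on all higher models. The definition of the discriminant by lc thresholds gives $a_{\tilde B}(v|_{k(Z)})\leq a_B(v)$. By \cite[Theorem 1.1]{BSing}, the log discrepancies of $(\tilde Z,\tilde B)$ are at least $2\delta$ for some $\delta=\delta(d,\eps)>0$. Since $M+q^*A$ is nef and big, it is $\QQ$-linearly equivalent to an effective $M'$ such that the log discrepancies of $(\tilde Z,\tilde B+M')$ are at least $\delta$. Take $\Delta=q_*(\tilde B+M')$.
\end{proof}

We will also use two elementary estimates. Let $H$ be very ample on a normal projective variety $Y$ of dimension $d$. Adjunction on a general curve section gives
\begin{equation}\label{eq-adjunction}
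-K_Y\cdot H^{d-1}\leq(d+1)H^d.
\end{equation}
A prime divisor of degree $e$ lies on a cone of degree $e$ which does not contain $Y$. So for every effective $\QQ$-divisor $D$,
\begin{equation}\label{eq-cone}
(D\cdot H^{d-1})H-D\ \text{ is $\QQ$-linearly equivalent to an effective divisor.}
\end{equation}

\subsection{Curves in Fano fibers}
Let $W$ be smooth and projective and let $\psi\colon W\rat T$ be dominant. We write $\Lambda_T$ for the divisor class of the saturation of $\psi^*\omega_T$ in $\Omega_W^{\dim T}$. It depends only on the subfield $k(T)$.

\begin{lemma}\label{lem-conormal}
Let $W\to Y$ be a birational morphism to a normal variety. Let $Y\to Z$ be a contraction whose general fiber $V$ is a klt Fano variety of positive dimension. Let $C\subset V$ be a general complete intersection curve of very ample divisors, viewed as a curve in $W$. Then $\Lambda_T\cdot C\leq0$, and $\Lambda_T\cdot C\leq-1$ unless $k(T)\subset k(Z)$.
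\end{lemma}

\begin{proof}
We first show that a nonzero torsion-free quotient $\cQ'$ of $T_V$ has positive degree on $C$. On a small $\QQ$-factorialization of $V$, the class $c_1(\cQ')$ is nonnegative on all movable curve classes by \cite[Theorem 1.4]{Ou}, which applies to $\QQ$-factorial lc varieties with nef anticanonical class. So it is pseudo-effective \cite{BDPP}. It is then $\QQ$-effective, because this variety is a Mori dream space \cite[Corollary 1.3.2]{BCHM}. If its degree were zero, $\det\cQ'$ would be torsion. The associated quasi-\'etale cover of $V$ would be a klt Fano variety with a nonzero reflexive form of positive degree. This is impossible by \cite{QZhang} and \cite[Theorem 5.1]{GKKP}.

Let $\cQ$ be the torsion-free quotient of $T_W$ by the tangent sheaf of the fibers of $\psi$, so that $c_1(\cQ)=-\Lambda_T$. We restrict to the open subset of $V$ along which $W\to Y$ is an isomorphism and $\cQ$ is locally free. Its complement has codimension at least $2$, so it contains $C$. There $T_W$ is an extension of a trivial bundle by $T_V$. If $\cQ'$ is the image of $T_V$ in $\cQ|_V$, then $\cQ|_V/\cQ'$ is globally generated. Hence the integer $c_1(\cQ)\cdot C$ is nonnegative, and positive unless $\cQ'=0$. In that case $\psi$ contracts $V$, so $k(T)\subset k(Z)$.
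\end{proof}

\section{Pairs of small degree}\label{sect-small}
In this section, we bound the Picard number of a minimal model whose log canonical class has small degree on suitable curves. The argument runs through a tower of Mori fiber spaces, as in the proofs of boundedness for rationally connected Calabi--Yau pairs in \cite{BDS,BSing}. Our pairs are only close to being Calabi--Yau, so we have to follow an error term along the tower.

Throughout the section, $W$ is a smooth projective variety and $\gamma$ is a movable curve class on $W$ such that
\begin{equation}\label{eq-negative}
\Lambda_T\cdot\gamma\leq-1\quad\text{for every dominant map }W\rat T\text{ with }\dim T>0.
\end{equation}
None of our constants will depend on $W$ or $\gamma$.

Let $\psi\colon W\rat Y$ be dominant, with $Y$ projective and $\QQ$-factorial. For a prime divisor $w\subset W$, let $v_w$ be the restriction of $\ord_w$ to $k(Y)$, or to any subfield under consideration. It is either trivial or equal to $m\ord_P$, for a prime divisor $P$ over $Y$ and an integer $m\geq1$. For a $\QQ$-Cartier divisor $D$ on a model of $Y$, put
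$$\psi^*D=\sum_wv_w(D)\,w,\qquad\deg D=\psi^*D\cdot\gamma.$$
The degree of a pseudo-effective divisor is nonnegative. If a top form on $Y$ has order $e$ along $P$, its pullback has order $m(e+1)-1$ along $w$. The order is $0$ if $v_w$ is trivial. Writing $a_Y$ for the log discrepancy with respect to $(Y,0)$, we obtain
\begin{equation}\label{eq-ramification}
\Lambda_Y\sim_\QQ\psi^*K_Y+\sum_{v_w\text{ nontrivial}}(a_Y(v_w)-1)\,w.
\end{equation}

\begin{definition}
A $\QQ$-factorial klt pair $(Y,B)$ dominated by $W$ is \emph{$\theta$-small} if $K_Y+B$ is nef and big and there is an effective $\QQ$-divisor $E=\sum E_ww$ on $W$, called the \emph{error}, such that
$$a_B(v_w)\leq1+E_w\ \text{ for all }w,\qquad\deg(K_Y+B)+E\cdot\gamma\leq\theta.$$
\end{definition}

\begin{proposition}\label{prop-small}
For all $d$ and $\eps>0$ there are $\eps'>0$ and $r$ such that for every $\eta>0$ there is $\theta>0$ with the following property. Let $(Y,B)$ be an $\eps$-lc, $\theta$-small pair of dimension $d$ with error $E$. Then there are a $\QQ$-factorial model $Y_0$ of $Y$, an $\eps'$-lc pair $(Y_0,B_0)$ and a very ample divisor $H_0$ on $Y_0$ with $H_0^d\leq r$ such that
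\begin{enumerate}
\item[(a)] $K_{Y_0}+B_0\sim_\QQ cH_0$ with $0\leq c\leq\eta$;
\item[(b)] $a_{B_0}\leq a_B$;
\item[(c)] for every prime divisor $P$ on $Y_0$ which is not a divisor on $Y$, there is $w$ such that $v_w$ is a positive multiple of $\ord_P$ and $a_B(v_w)-a_{B_0}(v_w)\geq E_w$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Write $\theta=\kappa^2$, where $\kappa\leq\frac12$ is a small rational number to be chosen in Step 5.

\smallskip
\noindent\emph{Step 1: making the canonical class negative.}
Call $w$ \emph{special} if $v_w$ is nontrivial, $a_Y(v_w)<1$ and $E_w\leq\kappa(1-a_Y(v_w))$. If $w$ is special and $v_w=m\ord_P$, then $a_B(\ord_P)\leq a_Y(\ord_P)\leq a_Y(v_w)<1$. By \cite[Corollary 1.4.3]{BCHM}, there is a $\QQ$-factorial crepant model $(\hat Y,\hat B)\to(Y,B)$ which extracts exactly these divisors $P$. The coefficient $b_P$ of $P$ in $\hat B$ satisfies
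\begin{equation}\label{eq-special}
E_w\leq\kappa\,b_P.
\end{equation}
We have $a_{\hat Y}\geq a_Y$, and $a_{\hat Y}(v_w)\geq1$ for special $w$. So $1-a_{\hat Y}(v_w)\leq E_w/\kappa$ whenever $v_w$ is nontrivial. By \eqref{eq-negative} and \eqref{eq-ramification},
$$\deg K_{\hat Y}\leq-1+\theta/\kappa\leq-\tfrac12.$$

\noindent\emph{Step 2: a Mori fiber space.}
Let $s\geq0$ be the least number such that $K_{\hat Y}+s\hat B$ is pseudo-effective. Then $s<1$, and $0\leq\deg(K_{\hat Y}+s\hat B)\leq\theta-\frac12(1-s)$. Hence $s\geq1-2\theta$.

The divisor $\hat D=K_{\hat Y}+\hat B$ is semi-ample and big. The class $K_{\hat Y}+s\hat B$ is not big, and it is a positive multiple of $K_{\hat Y}+\frac s{1-s}\hat D$, the log canonical class of a klt pair with big boundary. By \cite{BCHM} it has a good minimal model. Over the ample model, the anticanonical class of this minimal model is big, so a further MMP over the ample model ends with a Mori fiber space.

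We obtain a birational contraction $\hat Y\rat Y'$ and a Mori fiber space $\pi\colon Y'\to Z$. Here $Y'$ and $Z$ are $\QQ$-factorial, and the pushforward $B'$ of $s\hat B$ satisfies
$$K_{Y'}+B'\sim_\QQ\pi^*L\ \text{ with $L$ nef},\qquad a_{B'}\geq a_B.$$
(Intersecting with a curve in a fiber shows that $s$ is rational.) In particular, $(Y',B')$ is $\eps$-lc.

\smallskip
\noindent\emph{Step 3: the base.}
Choose an ample $\QQ$-divisor $A$ on $Z$ with $\deg A\leq\theta$, and let $(Z,\Delta)$ be the $\delta$-lc pair given by Lemma \ref{lem-base}. Then $K_Z+\Delta$ is ample. Define
$$E'=E+\psi^*(K_Y+B)-\psi^*(K_{Y'}+B'),$$
so that $E'_w=E_w+a_{B'}(v_w)-a_B(v_w)\geq0$. We have $a_\Delta(v_w)\leq a_{B'}(v_w)\leq1+E'_w$ and $\deg(K_Z+\Delta)+E'\cdot\gamma\leq2\theta$. Thus $(Z,\Delta)$ is $2\theta$-small with error $E'$.

Let $0<\eta_1\leq1$, also to be chosen in Step 5. If $\theta$ is small enough, induction gives an $\eps_1$-lc pair $(Z_0,\Delta_0)$ and a very ample $H$ with $H^{\dim Z}\leq r_1$. They satisfy (b) and (c) with respect to $(Z,\Delta)$ and $E'$, and $K_{Z_0}+\Delta_0\sim_\QQ c_1H$ with $0\leq c_1\leq\eta_1$. The constants $\eps_1$ and $r_1$ depend only on $d$ and $\eps$. We may assume that $\eps_1\leq\min\{\eps,\frac12\}$. If $Z$ is a point, all these divisors on the base are zero.

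\smallskip
\noindent\emph{Step 4: lifting the model of the base.}
On a common resolution $\tilde Z$ of $Z$ and $Z_0$, let $J$ be the pullback of $K_{Z_0}+\Delta_0$ minus the pullback of $K_Z+\Delta$. Then $v(J)=a_\Delta(v)-a_{\Delta_0}(v)\geq0$ for all $v$.

For each prime divisor $P$ on $Z_0$ which is not a divisor on $Z$, choose $w$ as in (c). Let $U_P$ be the prime divisor over $Y$ such that $v_w$ is a multiple of $\ord_{U_P}$. Let $\cS$ consist of the $U_P$ and all prime divisors on $Y'$. Every prime divisor on $Z_0$ is dominated by a member of $\cS$.

Let $\tilde Y$ be a log resolution which maps to $Y'$ and to $\tilde Z$ and on which the $U_P$ are divisors. Let $\Gamma$ be the crepant pullback of $B'$ plus the pullback of $J+A'$, where $A'\sim_\QQ A$ is a general effective divisor with coefficients at most $\frac12$. We can arrange that $\Gamma$ has simple normal crossings. By construction, $K_{\tilde Y}+\Gamma$ is $\QQ$-linearly equivalent to the pullback of $c_1H$.

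The coefficients of $\Gamma$ are at most $1-\eps_1$. This is clear for horizontal divisors and for the pullback of $A'$. The order function $v$ of any other divisor on $\tilde Y$ satisfies
$$a_\Gamma(v)=a_{B'}(v)-a_\Delta(v|_{k(Z)})+a_{\Delta_0}(v|_{k(Z)})\geq a_{\Delta_0}(v|_{k(Z)})\geq\eps_1.$$
Moreover, the members of $\cS$ have nonnegative coefficients in $\Gamma$. For divisors on $Y'$ this holds because $a_\Gamma\leq a_{B'}$. For $U_P$ and the corresponding $w$, it follows from
\begin{equation}\label{eq-lift}
a_\Gamma(v_w)\leq a_{B'}(v_w)-E'_w=a_B(v_w)-E_w\leq1.
\end{equation}

Only finitely many prime divisors on $\tilde Y$ lie outside $\cS$. Choose $Q\geq0$ with exactly these components, such that their coefficients in $\Gamma+Q$ lie in $(0,1)$. Then $(\tilde Y,\Gamma+Q)$ is klt. Its boundary is big over $Z_0$, since on the generic fiber its support contains that of the pullback of $B'$. By \cite{BCHM}, an MMP over $Z_0$ ends with a $\QQ$-factorial good minimal model $h\colon Y_0\to Z_0$.

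Since $K_{\tilde Y}+\Gamma+Q\sim_\QQ Q$ over $Z_0$, only components of $Q$ are contracted, and the pushforward $Q_0$ is semi-ample over $Z_0$. On the generic fiber $Q$ is exceptional over $Y'$, so $Q_0$ is vertical. Every prime divisor on $Z_0$ is dominated by a prime divisor which is not a component of $Q_0$. Thus $Q_0$ is very exceptional, and $Q_0=0$ by the negativity lemma for such divisors \cite[Lemma 3.3]{Bflips}.

The prime divisors on $Y_0$ are therefore exactly the members of $\cS$. The pushforward $\Gamma_0$ of $\Gamma$ is effective, and $K_{Y_0}+\Gamma_0\sim_\QQ c_1h^*H$. The pair $(Y_0,\Gamma_0)$ is crepant to $(\tilde Y,\Gamma)$, hence $\eps_1$-lc. The generic fibers of $h$ and $\pi$ are isomorphic in codimension one, so $-K_{Y_0}$ is big over $Z_0$.

Apply Theorem \ref{thm-ft} to $(Y_0,\Gamma_0+\frac12D)$ and the very ample divisor $2H$, where $D$ is the pullback of a general member of $|H|$. We find an integer $r=r(d,\eps)$ and a very ample $H_0$ on $Y_0$ with
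$$H_0^d\leq r,\qquad h^*H\cdot H_0^{d-1}\leq r.$$
By \eqref{eq-adjunction}, $\Gamma_0\cdot H_0^{d-1}\leq(d+2)r$.

\smallskip
\noindent\emph{Step 5: restoring the boundary.}
By \eqref{eq-cone} and Theorem \ref{thm-bab}(2), there is $t=t(d,\eps)>0$ such that $(Y_0,\Gamma_0+M)$ is lc whenever $M\geq0$ and $tH_0-M$ is pseudo-effective. Fix a rational number $c$ with $0<c\leq\min\{\eta,t/2\}$, and put $\tau=(1+\kappa)/s-1$. Choose first $\eta_1$ and then $\kappa$ so small that Step 3 applies and
$$\eta_1r+\tau(d+2)r<c.$$
By \eqref{eq-cone}, there is an effective divisor $M_0\sim_\QQ cH_0-c_1h^*H-\tau\Gamma_0$. Set
$$B_0=(1+\tau)\Gamma_0+M_0.$$
Then (a) holds. The pair $(Y_0,\Gamma_0+2(B_0-\Gamma_0))$ is lc by the choice of $c$, so $(Y_0,B_0)$ is $\eps'$-lc for $\eps'=\eps_1/2$.

A prime divisor $P$ on $Y'$ with coefficient $b_P$ in $\hat B$ has coefficient at least $sb_P$ in $\Gamma_0$, hence at least $(1+\kappa)b_P$ in $B_0$. Together with \eqref{eq-special} and \eqref{eq-lift}, this proves (c). It also shows that $a_{B_0}\leq a_B$ on all prime divisors of $Y_0$. Since $K_Y+B$ is nef, the negativity lemma on a common resolution gives (b).
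\end{proof}

\begin{corollary}\label{cor-picard}
For every $d$ there are $\theta_d>0$ and $\rho_d$ such that every $\frac12$-lc, $\theta_d$-small pair $(Y,B)$ of dimension $d$ satisfies $\rho(Y)\leq\rho_d$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop-small} with $\eps=\eta=\frac12$. By (b), the prime divisors on $Y$ which are exceptional over $Y_0$ have log discrepancy at most $1$ with respect to $(Y_0,B_0)$. Let $Y_1\to Y_0$ be a $\QQ$-factorial crepant model extracting them. By Theorem \ref{thm-ft}, $Y_1$ belongs to a bounded family. Since $Y_1\rat Y$ is a birational contraction, $\rho(Y)\leq\rho(Y_1)$.
\end{proof}

\section{Dynamical degrees close to one}\label{sect-gap}
In this section, we show that the first dynamical degrees of the birational transformations of a fixed variety do not accumulate at $1$. For surfaces, see \cite{DiF,BC}.

\subsection{Invariant sets of divisors}
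As in \cite{CC}, we look for an invariant set of divisorial valuations. Let $\alpha\in\cN(X)$ be nef, and suppose that $K_W+\alpha$ is pseudo-effective on one, hence every, smooth model $W$ on which $\alpha$ is defined. Let $S(\alpha)$ be the set of prime divisors on $W$ which do not occur in the negative part $N_\sigma(K_W+\alpha)$ of the divisorial Zariski decomposition \cite[Chapter III]{Nakayama}.

On a higher smooth model every exceptional divisor has positive discrepancy, so it occurs in the negative part. Thus $S(\alpha)$, viewed as a set of valuations, does not depend on $W$. For $\varphi$ as in \S\ref{sect-degrees}, we have
\begin{equation}\label{eq-monotone}
S(\varphi\alpha)=\varphi S(\alpha),\qquad S(\alpha)\subset S(\alpha')\ \text{ if $\alpha'-\alpha$ is nef}.
\end{equation}
If $(W,\Delta)$ is klt with $\Delta\equiv\alpha$ and has a minimal model $Y$, then $S(\alpha)$ is the set of prime divisors on $Y$.

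\begin{lemma}\label{lem-lattice}
For every $\rho$ there is $c(\rho)>1$ with the following property. Let $Y$ be a $\QQ$-factorial model with $\rho(Y)\leq\rho$, and let $\varphi$ be as in \S\ref{sect-degrees}. Suppose either that $\varphi$ permutes the prime divisors on $Y$, or that $Y$ is smooth and not uniruled. Then $\lambda_1(\varphi)=1$ or $\lambda_1(\varphi)\geq c(\rho)$.
\end{lemma}

\begin{proof}
In the first case let $\Sigma=\emptyset$. In the second case $K_Y$ is pseudo-effective \cite{BDPP}, and we let $\Sigma$ be the set of components of $N_\sigma(K_Y)$. In both cases $\varphi$ permutes the prime divisors outside $\Sigma$; in the second they form $S(0)$. So $\varphi$ induces an automorphism $M$ of $N^1(Y)/\langle\Sigma\rangle$ preserving the lattice of Weil divisor classes. For $H$ ample on $Y$, the class $M^m[H]$ is the image of the pushforward of $\varphi^mH$ to $Y$, which is movable.

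The closed movable cone meets $\langle\Sigma\rangle$ only in $0$. Indeed, suppose $P\equiv D^+-D^-$ lies in it, where $D^\pm\geq0$ are supported on $\Sigma$ and have no common component. Then $D^+=N_\sigma(D^+)=N_\sigma(P+D^-)$ is contained in $D^-$, so $D^+=0$ and $P\equiv0$.

It follows that the norm of $M^m[H]$ is comparable to $\varphi^mH\cdot H^{\dim Y-1}$. Ample classes span, so $\lambda_1(\varphi)$ is the spectral radius of $M$. Finally, only finitely many monic integral polynomials of degree at most $\rho$ have all their roots in the disc of radius $2$.
\end{proof}

\subsection{Rationally connected fibers}
Let $X$ be a complex projective variety and $f\in\Bir(X)$. By a \emph{step} we mean a dominant map $\pi\colon X\rat Z$ whose general fiber is rationally connected of positive dimension, such that $\pi\circ f=f_Z\circ\pi$ for some $f_Z\in\Bir(Z)$. A step is \emph{minimal} if it is not a composition of two steps.

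Let $k$ be the algebraic closure of $\CC(Z)$, and let $F$ be a model of the geometric generic fiber. The group $\Gal=\Gal(k/\CC(Z))$ acts on $k(F)$. The automorphism $f^*$ of $\CC(X)$ extends to an automorphism $\varphi$ of $k(F)$ which preserves $k$ and normalizes $\Gal$. The number $\lambda_1(\varphi)$ is the first relative dynamical degree of $f$. By the product formula \cite[Theorem 1.1]{DN},
\begin{equation}\label{eq-product}
\lambda_1(f)=\max\{\lambda_1(f_Z),\lambda_1(\varphi)\}.
\end{equation}

\begin{proposition}\label{prop-step}
For every $d$ there is $c_d>1$ such that, for every minimal step of relative dimension $d$, either $\lambda_1(\varphi)=1$ or $\lambda_1(\varphi)\geq c_d$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm-bab}(1), there is $b=b(d)$ such that every $\frac12$-lc Fano variety $V$ of dimension at most $d$ has a very ample divisor whose curve sections satisfy $-K_V\cdot C\leq b$. With the constants of Corollary \ref{cor-picard}, put $l=d+\rho_d+1$, and choose a rational $\delta>0$ with
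$$db\bigl((1+2\delta)^l-1\bigr)\leq\theta_d.$$
Assume that $\lambda_1(\varphi)<1+\delta$. By Lemma \ref{lem-lattice}, it suffices to find a $\QQ$-factorial model of $F$ of Picard number at most $\rho_d$ whose prime divisors are permuted by $\varphi$.

\smallskip
\noindent\emph{Step 1: a slowly increasing sequence of classes.}
Let $H\in\cN(F)$ be the restriction of an ample divisor on $X$. Put $H_m=\varphi^mH$ and $\beta_j=\sum_{m=0}^j(1+\delta)^{j-m}H_m$. These classes are semi-ample, big and $\Gal$-invariant, and
$$\beta_{j+1}=(1+\delta)\beta_j+H_{j+1}=\varphi\beta_j+(1+\delta)^{j+1}H.$$
By Siu's criterion \cite[Theorem 2.2.15]{Laz}, $H_m\leq d\,\frac{H_m\cdot H^{d-1}}{H^d}H$. Since $\lambda_1(\varphi)<1+\delta$ and $\beta_j\geq(1+\delta)^jH$, there is $j_0$ such that $H_{j+1}\leq\delta\beta_j$ for $j\geq j_0$.

Put $\alpha_j=t\beta_{j_0+j}$. As $F$ is uniruled, we can choose the rational number $t>0$ so that $K+\alpha_d$ is not pseudo-effective but $K+(1+\delta)\alpha_d$ is big. Here $K$ is the canonical class of a high smooth model. Then $K+\alpha_j$ is big for $j>d$, and
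\begin{equation}\label{eq-alpha}
\alpha_{j+1}-\alpha_j\ \text{ and }\ \alpha_{j+1}-\varphi\alpha_j\ \text{ are nef},\qquad\alpha_l\leq(1+2\delta)^l\alpha_0.
\end{equation}
On a smooth model, we represent each $\alpha_j$ by a general effective $\QQ$-divisor with coefficients at most $\frac12$. The resulting pair is $\frac12$-lc.

\smallskip
\noindent\emph{Step 2: the curves.}
By \cite[Corollary 1.3.3]{BCHM}, a $(K+\alpha_d)$-MMP ends with a Mori fiber space. Its general fiber is a $\frac12$-lc Fano variety. Let $L\subset k(F)$ be the function field of its base, and put
$$L_i=\bigcap_{0\leq j\leq i}\ \bigcap_{\sigma\in\Gal}\varphi^{-j}\sigma L.$$
These fields are algebraically closed in $k(F)$ and have transcendence degree less than $d$ over $k$. So $L_i=L_{i+1}$ for some $i<d$. Then $L_i\subset\varphi^{-1}L_i$, and equality holds by transcendence degree. Thus $L_i$ is stable under $\varphi$ and $\Gal$.

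It therefore comes from an $f$-equivariant factorization $X\rat T\rat Z$. The general fibers of $X\rat T$ are uniruled, so the relative maximal rationally connected fibration of $X$ over $T$ is a step through which $\pi$ factors. By minimality, $L_i=k$.

We can thus choose at most $d$ of the fields $\varphi^{-j}\sigma L$, with $j<d$, whose intersection is $k$. Each is the function field of the base of a Mori fiber space for $K+\varphi^{-j}\alpha_d$. Note that $\varphi^{-j}\alpha_d\geq\alpha_0$ by \eqref{eq-alpha}.

Let $W$ be a smooth model of $F$ which dominates these Mori fiber spaces and on which $\alpha_0,\dots,\alpha_l$ and the $\varphi^{-j}\alpha_d$ are defined. In a general fiber $V$ of each, take a general curve section $C$ with $-K_V\cdot C\leq b$. The morphism from $W$ is an isomorphism near $C$, so
$$(K_W+\alpha_0)\cdot C<0,\qquad\alpha_0\cdot C<-K_W\cdot C\leq b.$$
Let $\gamma$ be the sum of the classes of these curves. It is movable, and it satisfies \eqref{eq-negative} by Lemma \ref{lem-conormal}. By \eqref{eq-alpha} and the choice of $\delta$,
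$$(K_W+\alpha_l)\cdot\gamma\leq\theta_d.$$

\noindent\emph{Step 3: the invariant model.}
For $d<j\leq l$, let $\Delta_j$ be our representative of $\alpha_j$ on $W$, and let $(Y_j,B_j)$ be a $\QQ$-factorial minimal model of $(W,\Delta_j)$. Write $\psi\colon W\rat Y_l$ and
$$K_W+\Delta_l=\psi^*(K_{Y_l}+B_l)+E.$$
Then $E\geq0$ and $a_{B_l}(\ord_w)=a_{\Delta_l}(\ord_w)+E_w\leq1+E_w$. So $(Y_l,B_l)$ is $\theta_d$-small, and $\rho(Y_l)\leq\rho_d$ by Corollary \ref{cor-picard}.

The set of prime divisors on $Y_j$ is $S_j=S(\alpha_j)$. By \eqref{eq-monotone} and \eqref{eq-alpha},
$$S_j\cup\varphi S_j\subset S_{j+1}.$$
The set $S_{j+1}\setminus S_j$ has $\rho(Y_{j+1})-\rho(Y_j)$ elements. There are $\rho_d+1$ models $Y_j$, so $S_j=S_{j+1}$ for some $j$. Then $\varphi S_j\subset S_j$. But $\varphi S_j$ is the set of prime divisors on the model $\varphi Y_j$, which is $\QQ$-factorial and has the same Picard number as $Y_j$. Hence $\varphi S_j=S_j$, as required.
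\end{proof}

\begin{corollary}\label{cor-gap}
For every complex projective variety $X$ there is $c>1$ such that no $f\in\Bir(X)$ satisfies $1<\lambda_1(f)<c$.
\end{corollary}

\begin{proof}
Let $X\rat Z$ be the maximal rationally connected fibration, with $Z$ smooth and projective. It is $\Bir(X)$-equivariant, and $Z$ is not uniruled \cite{GHS}. Given $f$, factor this fibration into minimal steps. By \eqref{eq-product}, $\lambda_1(f)$ is the maximum of $\lambda_1(f_Z)$ and the relative dynamical degrees of the steps. By Lemma \ref{lem-lattice} and Proposition \ref{prop-step}, we can take for $c$ the minimum of $c(\rho(Z))$ and $c_1,\dots,c_{\dim X}$.
\end{proof}

\section{The dynamical rank}\label{sect-main}
We now combine the results of \S\ref{sect-characters} and \S\ref{sect-gap}.

\begin{theorem}\label{thm-main}
Let $X$ be a complex projective variety of dimension $n\geq1$ and let $G\subset\Bir(X)$ be a virtually solvable group. Then there are a normal subgroup $G_1\subset G$ of index at most $n!$ and homomorphisms $\chi_1,\dots,\chi_n\colon G_1\to\RR$ with sum zero such that
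\begin{enumerate}
\item $\log\lambda_1(g)=\max_i\chi_i(g)$ for every $g\in G_1$;
\item $N(G_1)$ is a normal subgroup, and $G_1/N(G_1)$ is free abelian of rank at most $n-1$.
\end{enumerate}
If $G$ is commutative, we can take $G_1=G$.
\end{theorem}

\begin{proof}
Take $G_0$ and $\chi=(\chi_1,\dots,\chi_n)$ from Theorem \ref{thm-characters}. We may assume that $G_0$ is normal in $G$. Since $\sum\chi_i=0$, we have $N(G_0)=\ker\chi$.

The convex hull of the $\chi_i$ in $\operatorname{Hom}(G_0,\RR)$ is determined by the function $\max_i\chi_i=\log\lambda_1$, which is invariant under conjugation by $G$. Hence $G$ permutes its vertices. Let $G_1\supset G_0$ be the kernel of this action. It has index at most $n!$, and it equals $G$ if $G$ is commutative.

Conjugation by $G_1$ fixes every $\chi_i$, so $G_0/N(G_0)$ is central in $G_1/N(G_0)$. Let $e=[G_1:G_0]$. The transfer $g\mapsto g^e$ is then a homomorphism $G_1\to G_0/N(G_0)$. We extend $\chi$ to $G_1$ by $\chi(g)=\chi(g^e)/e$. Since $\lambda_1(g^e)=\lambda_1(g)^e$, statement (1) holds, and $N(G_1)=\ker\chi$.

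Let $c$ be the constant of Corollary \ref{cor-gap}. If $|\chi_i(g)|<\log c$ for all $i$, then $\lambda_1(g)=1$, so $\chi(g)=0$. Therefore $\chi(G_1)$ is a discrete subgroup of the hyperplane $\sum x_i=0$ in $\RR^n$. This proves (2).
\end{proof}

\begin{corollary}\label{cor-main}
Let $G\subset \Bir(X)$ be a commutative group such that $\lambda_1(g)>1$ for all $g\neq1$. Then $G\cong\ZZ^r$ with $r\leq n-1$. The bound is attained for $X=\PP^n$.
\end{corollary}

\begin{proof}
The first statement is Theorem \ref{thm-main} with $G_1=G$ and $N(G)=1$. For the second, take a totally real number field of degree $n$. Its totally positive units form a group isomorphic to $\ZZ^{n-1}$, which embeds in $\operatorname{GL}_n(\ZZ)$ through its action on the ring of integers. Every nontrivial element has spectral radius greater than $1$. This spectral radius is the first dynamical degree of the associated monomial transformation of $\PP^n$ \cite{HP}.
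\end{proof}

\end{document}
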